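# Ax–Kochen–Ershov principles modulo $p$ for all henselian fields of mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jahnke, Ketelsen and Vermeulen proved that the theory of a henselian valued field of mixed characteristic $(0,p)$ is determined by its pointed value group and an expansion of the ring $\mathcal O/p$, provided that $\mathcal O/p$ is semiperfect. We prove such a principle for all henselian fields of mixed characteristic. For odd $p$, their language $\mathcal L_{\rm Witt}$ suffices whenever there is no finitely ramified coarsening. In general a larger language is necessary. For elementary and existentially closed extensions, the language of rings always suffices.

## 1. Introduction

Fix a prime $p$. Unless stated otherwise, valued fields have mixed characteristic $(0,p)$. We write $v$ for the valuation of $K$ and $\mathcal O_K$ for its valuation ring. Let
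$$w_n(X_0,\dots,X_n)=\sum_{i=0}^n p^iX_i^{p^{n-i}}.$$
The language $\mathcal L_{\rm Witt}$ of [JKV] expands the ring $\mathcal O_K/p$ by the relations $w_n(x)\equiv w_n(y) \bmod p^{n+1}$, for $n\ge0$. These depend only on $x$ and $y$ modulo $p$.

### Known results

The theory of a henselian field $K$ is determined by the theories of $(vK,vp)$ and of *all* the rings $\mathcal O_K/p^n$ (van den Dries [vdD]). Reductions to a single quotient of $\mathcal O_K$ are known for two classes.

* **Finitely ramified fields.** Anscombe, Dittmann and Jahnke [ADJ] reduce to the value group and an expansion of the residue field, extending work of Ershov and Ziegler. Lee and Lee [LL1, LL2] reduce to the value group and one pure ring $\mathcal O_K/\mathfrak m^N$, and determine the optimal $N$.
* **Fields with $\mathcal O_K/p$ semiperfect**, that is, with surjective Frobenius. Jahnke and Kartas [JK] reduce $\preceq$ and $\preceq_\exists$ to the value group and the pure ring $\mathcal O_K/p$. The main theorem of Jahnke, Ketelsen and Vermeulen [JKV] reduces $\equiv$ and $\equiv_\exists$ to $(vK,vp)$ and the $\mathcal L_{\rm Witt}$-structure $\mathcal O_K/p$. The value groups can be omitted there when they are regular.

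Neither class contains the maximal tamely ramified extension of $\mathbb Q_p$, or the henselization of $\mathbb C_p(T)$ for the Gauss valuation.

### New results

For $m\geq1$ put
$$R_m(K)=\mathcal O_K/\{x: x^m\in p\mathcal O_K\}.$$
Thus $R_1(K)=\mathcal O_K/p$. If $K$ is finitely ramified and $m$ is large, then $R_m(K)$ is the residue field.

The language $\mathcal L_{\rm cong}$ expands the ring $R_m(K)$ by a predicate for its maximal ideal and, for each $f\in\mathbb Z[X_1,\dots,X_k]$ and $N\ge1$, a predicate for the image of
$$\{x\in\mathcal O_K^k: f(x)\equiv0 \bmod p^N\}.$$
For this language only, $\mathrm{Th}_\exists$ refers to existential sentences in which the added predicates occur positively. For $m=1$, these predicates include those of $\mathcal L_{\rm Witt}$.

**Theorem A.** *Let $K$ and $L$ be any henselian valued fields of mixed characteristic $(0,p)$. Let $m\ge1$, and regard $R_m(K)$ and $R_m(L)$ as $\mathcal L_{\rm cong}$-structures.*

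1. *$K\equiv L$ if and only if $R_m(K)\equiv R_m(L)$ and $(vK,vp)\equiv(vL,vp)$. The last condition can be omitted if both groups are regular.*
2. *$\mathrm{Th}_\exists(K)\subseteq \mathrm{Th}_\exists(L)$ if and only if $\mathrm{Th}_\exists(R_m(K))\subseteq\mathrm{Th}_\exists(R_m(L))$.*

Let $\Delta$ be the smallest convex subgroup of $vK$ containing $vp$, and $\Delta^-$ the largest not containing it. Embed $\Delta/\Delta^-$ in $\mathbb R$ with $vp\mapsto1$, and let $e(K)\le\infty$ be the index of $\mathbb Z$ in the image. In rank one this is the usual ramification index. In general, $e(K)<\infty$ means that $K$ has a finitely ramified coarsening.

**Theorem B.** *Let $K$ and $L$ be henselian, and suppose that one of the following holds:*

* *(a) $p$ is odd and $e(K)=\infty$;*
* *(b) $K$ has a valued subfield $K_0$ with $e(K_0)=\infty$ and $\mathcal O_{K_0}/p$ semiperfect;*
* *(c) $e(K)=1$.*

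*Then both parts of Theorem A hold for $m=1$ with $\mathcal L_{\rm Witt}$ in place of $\mathcal L_{\rm cong}$.*

A field with $\mathcal O_K/p$ semiperfect satisfies (b) or (c). So Theorem B contains the main theorem of [JKV], and also removes the value group from its existential half. Section 6 shows that neither hypothesis in (a) can be dropped.

**Theorem C.** *Let $K\subseteq L$ be any henselian valued fields of mixed characteristic $(0,p)$. Let $\varpi\in\mathcal O_K$ satisfy $\sqrt{\varpi\mathcal O_K}=\sqrt{p\mathcal O_K}$, for example $\varpi=p$. Then*
$$K\preceq L\iff \mathcal O_K/\varpi\preceq\mathcal O_L/\varpi\ \text{ as rings, and }\ vK\preceq vL.$$
*The same holds with $\preceq_\exists$ throughout.*

**Theorem D.** *Let $K$ and $L$ be henselian, with $e(K)=\infty$ and $vp\notin p^d\,vK$ for some $d\geq 1$. Then $K\equiv L$ if and only if $\mathcal O_K/p^{d+3}\equiv\mathcal O_L/p^{d+3}$ as rings and $(vK,vp)\equiv(vL,vp)$.*

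### Method

The proof in [JKV] interprets $\mathcal O/p^{n+1}$ in $\mathcal O/p$ through $w_n$, which requires semiperfectness. We instead lift homomorphisms non-canonically.

By the classical coarsening argument, also used in [JK, JKV], it suffices to work with spherically complete valuation rings of rank one. When the value group is $\mathbb R$, we show that lifting a homomorphism one step is obstructed by a single equation (Section 2). This obstruction vanishes over a suitable base, which gives Theorem C. Without a base, we control it by the Cartier operator and a Newton iteration (Section 3).

## 2. Lifting one step

A *rank one ring* is the valuation ring $A$ of a field of characteristic $0$ with a real valuation $\nu$ such that $\nu(p)=1$. Call $A$ *full* if its value group is $\mathbb R$ and it is spherically complete, meaning that every nest of closed balls has a common point. Full rings are complete.

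For real $s>0$ write $p^sA=\{x:\nu(x)\ge s\}$ and $s^+=s+\min(s,1)$. By the binomial theorem,
$$x\equiv y \bmod p^s\ \Longrightarrow\ x^p\equiv y^p \bmod p^{s^+}. \tag{1}$$
So, given $r>0$ and $N$, the class of $x^{p^M}$ modulo $p^N$ depends only on $x \bmod p^r$ once $M$ is large.

Let $W_n(A)$ be the ring of Witt vectors $(x_0,\dots,x_n)$. We use the Teichmüller map $[\,\cdot\,]$, the Frobenius $F:W_{n+1}\to W_n$ and the Verschiebung $V:W_{n-1}\to W_n$. The map $w_n:W_n(A)\to A$ is a ring homomorphism, with $w_nF=w_{n+1}$ and $w_nV=pw_{n-1}$.

For $s\ge1$, (1) shows that $w_n(x)\bmod p^{n+s}$ depends only on $x\bmod p^s$. Thus a homomorphism $\psi:A\to A'/p^s$ gives a ring homomorphism
$$W_n(A)\to A'/p^{n+s},\qquad x\mapsto w_n(\psi x).$$

In Sections 2 and 3, $A$ and $A'$ are full unless stated otherwise. The first lemma is well known (cf. [KL]).

**Lemma 2.1.** *A system of linear equations over $S=A'/p^t$, in any number of unknowns, is solvable if every finite subsystem is.*

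*Proof.* Let $h:J\to S$ be a linear map on an ideal $J$. If $x\in A'$ represents a nonzero element of $J$, then $h(x)$ is killed by $p^{t-\nu(x)}A'$. Hence $\{y\in A': h(x)=xy \text{ in } S\}$ is a nonempty closed ball. These balls are nested, and multiplication by a common point extends $h$. By Baer's criterion, $S$ is an injective $S$-module.

A finitely solvable system defines a linear map to $S$ on the span of its left-hand sides, inside the free module on the unknowns. Any extension to the free module is a solution. ∎

Call a finite tuple $b$ in a rank one ring *independent* if its residues are $p$-independent in the residue field $k$. Below, $I$ ranges over multi-indices with entries in $\{0,\dots,p-1\}$. For independent $b$, dividing by a coefficient of least value gives
$$\nu\Big(\sum_I x_I^p\,b^I\Big)=\min_I\nu(x_I^p). \tag{2}$$
Let $P=P_A=\{x^p+py:x,y\in A\}$. This is a subring, being the image of $w_1$.

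**Lemma 2.2.** *Given a finite subset of $A$, any independent tuple can be enlarged to an independent tuple $b$ such that $P[b]$ contains that subset.*

*Proof.* It suffices to treat one element $x$. Let $b$ be independent. For $0\le t\le1$ let $Y_t$ be the set of tuples $(x_I)$ in $A$ with $\nu(x-\sum x_I^pb^I)\ge t$. By (2) and the additivity of $p$th powers modulo $p$, each nonempty $Y_t$ is a product of closed balls. By spherical completeness there is a largest $t$ with $Y_t\neq\emptyset$.

If $t=1$, then $x\in P[b]$. Otherwise take $(x_I)\in Y_t$ and write
$$x=\sum x_I^pb^I+z^p\beta,\qquad \nu(z)=t/p,\quad \beta\in A^\times.$$
If $\beta$ had the same residue as some $\sum y_I^pb^I$, then $(x_I+zy_I)$ would contradict the maximality of $t$. So $(b,\beta)$ is independent, and $x\in P[b,\beta]$. ∎

Compare Gabber's use of finite $p$-bases for valuation rings of characteristic $p$ in [KST, Appendix].

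**Lemma 2.3.** *For a finite tuple $x$ in $A$ and integers $M,N\geq 1$, there are an independent tuple $b$, a tuple $\alpha$ in $A$ and a tuple $g$ of polynomials over $\mathbb Z$ with*
$$x\equiv g(\alpha^{p^M},b)\bmod p^N.$$
*The same holds in a discrete valuation ring with uniformizer $p$, with $b$ taken from any fixed lift of a $p$-basis of the residue field.*

*Proof.* Let $T_j(b)$ be the subring generated by $b$ and all $p^j$th powers, so $T_0(b)=A$. Suppose that $x$ lies in $T_j(b)+pA$. Only finitely many powers $\alpha^{p^j}$ are involved. Enlarge $b$ so that these $\alpha$ lie in $P[b]=T_1(b)+pA$. Then $x$ lies in $T_{j+1}(b)+pA$.

By induction $x=x'+px''$ with $x'$ in $T_M(b)$. Repeat with $x''$, for $N$ rounds in all. In the discrete case, the definition of a $p$-basis replaces Lemma 2.2. ∎

For $n\ge1$, call $\xi\in W_n(A)$ *distinguished of level $n$* if
$$w_n(\xi)=0\quad\text{and}\quad\nu(\xi_0)=p^{-n}.$$
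If $\nu(c)=1/p$, then $(c,-c^p/p)$ is distinguished of level $1$. If $\xi$ is distinguished of level $n\ge2$, then $F\xi$ is distinguished of level $n-1$, since $(F\xi)_0=\xi_0^p+p\xi_1$.

Call a homomorphism $\psi:A\to A'/p^s$ *good* if, for some distinguished $\xi$ of some level $n$, the vector $\psi\xi$ has a lift $\xi'\in W_n(A')$ with $w_n(\xi')\equiv0\bmod p^{s^+}$.

**Proposition 2.4.** *Let $\psi:A\to A'/p^s$ be good, let $b$ be independent, and let $b'$ be a lift of $\psi(b)$ to $A'$. Then $\psi$ lifts to a homomorphism $\Psi:A\to A'/p^{s^+}$ with $\Psi(b)=b'$.*

*Proof.* **Step 1: lifting on $P$.** Applying $F^{n-1}$ to $\xi$ and $\xi'$, we may assume $n=1$. By (1), the formula $(x,y)\mapsto\psi(x)^p+p\psi(y)$ defines a ring homomorphism $W_1(A)\to A'/p^{s^+}$. It kills $\xi$.

If $x^p+py=0$, then $x=z\xi_0$ for some $z\in A$, and so $(x,y)=[z]\xi$. The homomorphism therefore factors through a lift of $\psi|_P$:
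$$\psi^+:P\to A'/p^{s^+},\qquad x^p+py\mapsto\psi(x)^p+p\psi(y).$$

**Step 2: lifting on $P[b]$.** Since $\psi^+(b_i^p)=(b_i')^p$, we can extend $\psi^+$ to $P[X]/(X_i^p-b_i^p)_i$ by $X\mapsto b'$.

Suppose that $\sum z_Ib^I=0$ with $z_I\in P$. By (2), $z_I=py_I$ for some $y_I\in A$, and then $\sum y_Ib^I=0$. Hence
$$\sum\psi^+(z_I)(b')^I=p\,\psi\Big(\sum y_Ib^I\Big)=0 .$$
So the extension factors through $P[b]$. It lifts $\psi|_{P[b]}$.

**Step 3: lifting on $A$.** Choose a set-theoretic lift $\sigma:A\to A'/p^{s^+}$ of $\psi$. We seek $\Psi=\sigma+D$, where $D$ takes values in the square-zero ideal
$$p^sA'/p^{s^+}A'\cong A'/p^{\min(s,1)}.$$
The requirements on $\Psi$ are linear equations in the unknowns $D(x)$:
$$\begin{aligned}D(x+y)-D(x)-D(y)&=\sigma(x)+\sigma(y)-\sigma(x+y),\\ D(xy)-\sigma(x)D(y)-\sigma(y)D(x)&=\sigma(x)\sigma(y)-\sigma(xy),\end{aligned}$$
together with prescribed values for $D(1)$ and $D(b)$.

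Any finite subsystem is solvable: enlarge $b$ by Lemma 2.2, choose lifts for the new entries, and apply Step 2. Now use Lemma 2.1. ∎

For discrete rings we use the following instance of formal smoothness [Ma, Theorems 26.9 and 28.10].

**(FS)** *Let $E\subseteq A$ be discrete rank one rings with the same value group and separable residue field extension. Let $A'$ be a complete rank one ring that is an $E$-algebra. Then every $E$-algebra map $A\to A'/p^r$ lifts to an $E$-algebra map $A\to A'$.*

The same statement holds for full rings.

**Proposition 2.5.** *Let $E\subseteq A$ and $A'$ be full, with the residue field of $A$ separable over that of $E$. Let $j:E\to A'$ be a homomorphism. Then every $E$-algebra map $A\to A'/p^r$, with $r>0$, lifts to an $E$-algebra map $A\to A'$.*

*Proof.* Every $E$-algebra map $\psi:A\to A'/p^s$ is good: take $\xi\in W_1(E)$ distinguished and $\xi'=j\xi$. Add the linear equations $\Psi(x)=j(x)$, for $x\in E$, to the system in Step 3, with no prescribed tuple.

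Given a finite subsystem, choose $b_0$ independent in $E$ such that $P_E[b_0]$ contains the elements of $E$ involved. By separability, $b_0$ is independent in $A$. Enlarge it to $b$ so that $P_A[b]$ contains all elements involved, and choose $b'$ extending $j(b_0)$. The map from Step 2 agrees with $j$ on $P_E[b_0]$, so it solves the subsystem.

Thus $\psi$ lifts to an $E$-algebra map modulo $p^{s^+}$. Iterate and pass to the limit. ∎

## 3. Lifting without a base

We use two conditions on homomorphisms, for arbitrary rank one rings.

* A map $\varphi:A\to A'/p$ is *Witt* if $w_n(x)=0$ implies $w_n(\varphi x)\equiv0\bmod p^{n+1}$, for all $n$ and all $x\in W_n(A)$.
* A map $\varphi:A\to A'/p^r$ *preserves congruences* if, whenever $f$ is a polynomial over $\mathbb Z$, $N\ge1$ is an integer and $f(x)\equiv0\bmod p^N$ in $A$, some lift $x'$ of $\varphi(x)$ satisfies $f(x')\equiv0\bmod p^N$.

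The *level* of a full ring is the supremum of the levels of its distinguished vectors.

**Theorem 3.1.** *Let $A$ and $A'$ be full.*

1. *Every homomorphism $A\to A'/p^r$, with $0<r\le1$, that preserves congruences lifts to $A\to A'$.*
2. *If $p$ is odd or $A$ has infinite level, then every Witt homomorphism $A\to A'/p$ lifts to $A\to A'$.*

The difficult case is that of finite level, for which we need differentials. Put $\Omega=\Omega_{(A/p)/\mathbb F_p}$, and consider Serre's operator
$$\eta_n:W_n(A)\to\Omega,\qquad \eta_n(x)=\sum_{i=0}^n x_i^{p^{n-i}-1}dx_i .$$
In polynomial rings over $\mathbb Z$, whose modules of differentials are torsion-free, the same formula satisfies $dw_n=p^n\eta_n$. Specializing from there, and using $p\Omega=0$, we find that $\eta_n$ is additive and
$$\eta_n(xy)=w_n(x)\eta_n(y)+w_n(y)\eta_n(x),\qquad \eta_nF=0,\qquad\eta_nV=\eta_{n-1}. \tag{3}$$

The next proof is a Cartier operator argument written in coordinates.

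**Lemma 3.2.** *If $y\in W_j(A)$ and $\eta_j(y)=0$, then $\nu(y_0-a^p)\ge p^{-j}$ for some $a\in A$.*

*Proof.* Differentials commute with filtered colimits. So by Lemma 2.2 there is an independent $b$ such that the image $S$ of $P[b]$ in $A/p$ contains the $y_i$, and $\eta_j(y)=0$ holds already in $\Omega_{S/\mathbb F_p}$.

By (2), the $b^I$ form a basis of $S$ over the subring of $p$th powers of $A/p$. Hence $S$ has derivations $\partial=\partial/\partial b_l$ over this subring, and $\partial^p=0$. By (2), they preserve the ideals $J_t=S\cap (p^tA/pA)$ for $0<t\le1$.

We use the identity
$$\partial^{p-1}(x^{p-1}\partial x)=x^{p-1}\partial^px-(\partial x)^p,$$
valid for derivations in characteristic $p$. To check it, expand $\partial^p(x^p)/p$ by the Leibniz rule in the differential polynomial ring over $\mathbb Z$, and group the terms under cyclic permutation of the $p$ factors. Modulo $p$, only $x^{p-1}\partial^px$ and $(p-1)!(\partial x)^p$ remain.

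Put $h_k=\sum_{i\le k}y_i^{p^{k-i}-1}\partial y_i$. For $i<k$, its $i$th term is
$$\big(y_i^{p^{k-1-i}-1}\big)^p\,y_i^{p-1}\partial y_i.$$
The identity therefore gives $\partial^{p-1}h_k=-h_{k-1}^p$. So $h_k\in J_t$ implies $h_{k-1}\in J_{t/p}$.

Since $h_j=0$, we get $\partial y_0\in J_{p^{-j}}$ for each of our derivations. Write $y_0=\sum x_I^pb^I$ in $S$. By (2), all $x_I^p$ with $I\ne0$ lie in $J_{p^{-j}}$, as required. ∎

The next lemma extracts information modulo $p^{n+2}$ from the Witt condition.

**Lemma 3.3.** *Let $\xi$ be distinguished of level $n$, with $\xi_0=c^p$. Let $t\in A$ satisfy $t^{p^{n+1}}\eta_n(\xi)=0$.*

1. *There is $z\in W_{n+1}(A)$ with $z_0=tc$ and $w_{n+1}(z)=0$.*
2. *If $\Psi:A\to A'/p^2$ is a homomorphism whose reduction modulo $p$ is Witt, then*
$$\Psi(t)^{p^{n+1}}w_n(\Psi\xi)\equiv0\bmod p^{n+2}.$$

*Proof.* Fix $\Psi$ as in part 2. For part 1 alone, take the projection $A\to A/p^2$. Say that $y\in W_j(A)$ is *matched* by $z\in W_{j+1}(A)$ if
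$$w_j(y)=w_{j+1}(z)\quad\text{and}\quad w_j(\Psi y)\equiv w_{j+1}(\Psi z)\bmod p^{j+2}.$$
This relation is additive. The vector $[a^p]$ is matched by $[a]$. If $y$ is matched by $z$, then $Vy$ is matched by $Vz$.

*Claim. For $0\le j<n$, every $y\in W_j(A)$ with $\eta_j(y)=0$ is matched.*

For $j=0$, Lemma 3.2 gives $y_0=a^p+pa'$, which is matched by $(a,a')$.

For $0<j<n$ put $\zeta=F^{n-j}\xi$. It is distinguished of level $j$, and $\eta_j(\zeta)=0$ by (3). Since $j+2\le n+1$, the Witt condition gives
$$w_j(\Psi\zeta)\equiv w_n(\Psi\xi)\equiv0\bmod p^{j+2}.$$
So every multiple of $\zeta$ is matched by $0$, and is killed by $\eta_j$. By Lemma 3.2 we can write $y_0=a^p+a'\zeta_0$, and hence
$$y=[a^p]+[a']\zeta+Vy'$$
for some $y'\in W_{j-1}(A)$. By (3), $\eta_{j-1}(y')=0$. The claim follows by induction.

Now take $y=[t^p]\xi$. Then $w_n(y)=0$ and $\eta_n(y)=t^{p^{n+1}}\eta_n(\xi)=0$. Write $y=[(tc)^p]+Vy'$. Then $\eta_{n-1}(y')=0$, so $y'$ is matched by some $z'$. Thus $y$ is matched by $z=[tc]+Vz'$.

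In particular $w_{n+1}(z)=0$, which proves part 1. The Witt condition for $z$ gives $w_n(\Psi y)\equiv w_{n+1}(\Psi z)\equiv0\bmod p^{n+2}$, which is part 2. ∎

Suppose now that $A$ has finite level $n$, and fix a distinguished $\xi$ of that level. Multiplying by the Teichmüller lift of a unit, we arrange that $\xi_0$ is a $p$th power.

Then $\eta_n(\xi)\ne0$. Otherwise Lemma 3.3(1) with $t=1$ would give a distinguished vector of level $n+1$. By Lemma 2.2 we can therefore write
$$\eta_n(\xi)=\sum_i\lambda_i\,db_i,\qquad \mu:=\nu(\lambda_1)=\min_i\nu(\lambda_i)<1, \tag{4}$$
with $b$ independent and $\lambda_i\in A$.

We also note that **every homomorphism $\Psi:A\to A'/p^2$ preserves values that are at most $1$.** Indeed, let $N\geq2$ and $\nu(y)=1/N$. Then $y^N$ is $p$ times a unit, so $\Psi(y)$ has value $1/N$. If $\nu(x)\le1$, then $y^i\mid x\mid y^{i+1}$ for some $i\le N$. Apply $\Psi$ and let $N\to\infty$.

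**Lemma 3.4 (Newton iteration).** *In the situation of (4), let $s\ge1$, and let $s\ge2$ if $p=2$. Suppose that a homomorphism $\Psi:A\to A'/p^{s+1}$ satisfies*
$$w_n(\Psi\xi)\equiv0\bmod p^{n+s+\mu}.$$
*Then there is a homomorphism $\Phi:A\to A'$ with $\Phi\equiv\Psi\bmod p^s$.*

*Proof.* Our assumption on $s$ gives $(i-1)s\ge1+\nu(i)$ for all integers $i\ge2$. Since $\nu\binom{p^k}{i}=k-\nu(i)$ for $1\le i\le p^k$, it follows that
$$(x+\delta)^{p^k}\equiv x^{p^k}+p^kx^{p^k-1}\delta \bmod p^{k+s+1}\qquad(x\in A',\ \delta\in p^sA'). \tag{5}$$

The reduction of $\Psi$ modulo $p^s$ is good. Given $\delta\in p^sA'$, Proposition 2.4 lifts it to $\Psi_1:A\to A'/p^{s+1}$ with
$$\Psi_1(b_1)=\Psi(b_1)+\delta,\qquad \Psi_1(b_i)=\Psi(b_i)\quad(i\ne1).$$
The difference $D=\Psi_1-\Psi$ is a derivation into $p^sA'/p^{s+1}A'$, so it factors through $\Omega$. By (5) and (4),
$$w_n(\Psi_1\xi)-w_n(\Psi\xi)\equiv p^n\sum_i\Psi(\xi_i)^{p^{n-i}-1}D(\xi_i)\equiv p^n\Psi(\lambda_1)\delta \bmod p^{n+s+1}.$$
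As $\Psi(\lambda_1)$ has value $\mu$, we can choose $\delta$ so that $w_n(\Psi_1\xi)\equiv0\bmod p^{n+s+1}$.

Then $\Psi_1$ is good, so it lifts modulo $p^{s+2}$. Put $s'=s+1-\mu$ and reduce this lift modulo $p^{s'+1}$. The result satisfies the hypothesis of the lemma for $s'$, and agrees with $\Psi$ modulo $p^s$. Each repetition increases $s$ by the constant $1-\mu>0$, so the maps converge to the required $\Phi$. ∎

*Proof of Theorem 3.1.* Let $\varphi$ be the given map.

**Infinite level.** By Proposition 2.4 and completeness, it suffices to show that every lift $\psi:A\to A'/p^s$ of $\varphi$ is good. In part 2, apply the Witt condition to a distinguished vector of level $n\ge s$. In part 1, take an integer $N\ge s^+$. By (1), $w_n(x)\bmod p^N$ depends only on $x\bmod p^r$ when $n$ is large. For $\xi$ distinguished of such a level, some lift $\xi'$ of $\varphi\xi$ satisfies $w_n(\xi')\equiv0\bmod p^N$. Hence every lift does, and $\psi$ is good.

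**Finite level $n$, part 2.** Here $p$ is odd. The map $\varphi$ is good, so it lifts to $\Psi:A\to A'/p^2$. Choose $t$ with $\nu(t^{p^{n+1}})=1-\mu$. By (4), $t^{p^{n+1}}\eta_n(\xi)=0$. Since $\Psi$ preserves the value $1-\mu$, Lemma 3.3(2) gives
$$w_n(\Psi\xi)\equiv0\bmod p^{n+1+\mu}.$$
Apply Lemma 3.4 with $s=1$.

**Finite level $n$, part 1.** Choose $M$ such that $x^{p^M}\bmod p^3$ depends only on $x\bmod p^r$. By Lemma 2.3, write $\xi\equiv g(\alpha^{p^M},\beta)\bmod p^3$ with $\beta$ independent. Then
$$w_n\big(g(\alpha^{p^M},\beta)\big)\equiv0\bmod p^{n+3}.$$
So there are lifts $\alpha',\beta'$ of $\varphi(\alpha),\varphi(\beta)$ such that $\xi'=g((\alpha')^{p^M},\beta')$ satisfies $w_n(\xi')\equiv0\bmod p^{n+3}$.

Let $\psi:A\to A'/p^s$ be a lift of $\varphi$ with $s\le3$ and $\psi(\beta)=\beta'$. Then $\xi'$ lifts $\psi\xi$, so $\psi$ is good. Finitely many applications of Proposition 2.4 therefore give a lift $\Psi:A\to A'/p^3$ with $\Psi(\beta)=\beta'$. It satisfies $w_n(\Psi\xi)\equiv0\bmod p^{n+3}$. Apply Lemma 3.4 with $s=2$. ∎

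The discrete case uses Eisenstein polynomials, as in [ADJ, LL1, LL2].

**Proposition 3.5.** *Let $A$ and $A'$ be complete rank one rings, with $A$ discrete. A homomorphism $\varphi:A\to A'/p^r$ lifts to $A\to A'$ if it preserves congruences, or if $A$ has value group $\mathbb Z$.*

*Proof.* The second case is (FS) with $E=\mathbb Z_{(p)}$.

For the first, Cohen's structure theorem [Ma, §29] gives $A=C[\pi]\cong C[X]/(h)$. Here $C$ is a complete discrete valuation ring with uniformizer $p$, and $h$ is Eisenstein. Let $B\subseteq C$ lift a $p$-basis of the residue field $k$. Its residues are algebraically independent over $\mathbb F_p$, and $k$ is separable over the field they generate [Ma, §26]. By (FS) with $E=\mathbb Z[B]_{(p)}$, every choice of lifts of $\varphi(B)$ is realized by a lift $j:C\to A'$ of $\varphi|_C$.

Let $\delta$ be the value of the discriminant of $h$. Choose an integer $N>2\delta+r$, and then $M$ such that $x^{p^M}\bmod p^N$ depends only on $x\bmod p^r$. By Lemma 2.3 there is a polynomial $G$ over $\mathbb Z$ with
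$$h(X)\equiv G(\alpha^{p^M},b,X)\bmod p^N,$$
where $\alpha$ is in $C$ and $b$ is in $B$. Since $h(\pi)=0$, there are lifts $\alpha',b',\pi'$ of the images of $\alpha,b,\pi$ with $G((\alpha')^{p^M},b',\pi')\equiv0\bmod p^N$.

Choose $j$ with $j(b)=b'$, and let $H=j(h)$. Then $\nu(H(\pi'))\ge N$. The discriminant of $H$ has value $\delta$ and lies in the ideal $(H,H')$, so $\nu(H'(\pi'))\le\delta$. By Hensel's lemma, $H$ has a root congruent to $\pi'$ modulo $p^r$. Extend $j$ by sending $\pi$ to this root. ∎

## 4. From valued fields to rank one rings

For a valued field $K$ with valuation ring $\mathcal O$, put
$$\mathfrak p=\sqrt{p\mathcal O},\qquad\mathfrak q=\bigcap_np^n\mathcal O,\qquad A_K=\mathcal O_{\mathfrak p}/\mathfrak q .$$
Then $A_K$ is a rank one ring with value group $\Delta/\Delta^-$ and residue field $\operatorname{Frac}(\mathcal O/\mathfrak p)$.

Let $u$ be the coarsening of $v$ with valuation ring $\mathcal O[1/p]$. It is henselian if $v$ is, and $uK=vK/\Delta$. Its residue field is $K^\circ=\operatorname{Frac}A_K$, of characteristic $0$. We equip $K^\circ$ with the valuation ring $\mathcal O/\mathfrak q$, which is the preimage of $\mathcal O/\mathfrak p$ in $A_K$. Composing $u$ with this valuation gives back $v$.

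**Lemma 4.1** (cf. [AK, Theorem 1.13]). *The number $e(K)$ depends only on the existential theory of $(vK,vp)$. If $K$ is $\aleph_1$-saturated, then $uK\ne0$, and $A_K$ is full when $e(K)=\infty$ and complete and discrete otherwise.*

*Proof.* The existential theory records the rationals $a<a'$ for which some $\gamma\in vK$ satisfies $a\,vp<\gamma<a'\,vp$. These determine the closure of $\Delta/\Delta^-$ in $\mathbb R$, and hence $e(K)$.

Saturation gives a value above $\Delta$. If $\Delta/\Delta^-$ is dense, it also realizes every real number as a value.

A nest of closed balls in $A_K$ without a least member has a cofinal sequence $a_i+\pi_iA_K$ with $\nu(\pi_i)$ strictly increasing. Lift $a_i$ and $\pi_i$ to $\mathcal O_{\mathfrak p}$. The conditions $v(x-a_{i+1})\ge v(\pi_i)$ are finitely satisfied by the later $a_j$. A realization gives a point in all the balls. ∎

Now let $\mathfrak a_K\subseteq\mathcal O_K$ and $\mathfrak a_L\subseteq\mathcal O_L$ be ideals of one of two kinds:

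* both are $\{x:p\mid x^m\}$, and we put $r=1/m$; or
* both are generated by an element $\varpi$ of a common valued subfield, with $\sqrt{(\varpi)}=\sqrt{(p)}$, and we put $r=\nu(\varpi)$.

In both cases $\mathfrak a_KA_K=p^rA_K$. For the first kind this holds because $x^m\in p\mathcal O_{\mathfrak p}$ implies $(tx)^m\in p\mathcal O$ for some $t\in\mathcal O\setminus\mathfrak p$. So $A_K/p^r$ is the localization of $\mathcal O_K/\mathfrak a_K$ at its nilradical, and likewise for $L$.

Let $\varphi:\mathcal O_K/\mathfrak a_K\to\mathcal O_L/\mathfrak a_L$ be an injective local ring homomorphism. Locality is automatic if $\mathfrak a_K$ is principal, since then every non-unit has a nonzero annihilator. Localization gives a map
$$\varphi_A:A_K\to A_L/p^r.$$

**Lemma 4.2.**

1. *If $e(K)=\infty$, then $e(L)=\infty$.*
2. *If $\varphi$ preserves the predicates of $\mathcal L_{\rm cong}$, then $\varphi_A$ preserves congruences. If the ideals are $(p)$ and $\varphi$ preserves the predicates of $\mathcal L_{\rm Witt}$, then $\varphi_A$ is Witt.*
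3. *Every lift $\Phi:A_K\to A_L$ of $\varphi_A$ induces an embedding of valued fields $K^\circ\to L^\circ$. This is an isomorphism if $\varphi$ is bijective and $A_K$ and $A_L$ have the same value group.*

*Proof.* (1) The condition $e(K)=\infty$ says that $\mathcal O_K/\mathfrak a_K$ has nilpotent elements of arbitrarily large index.

(2) Let $f(a)\equiv0\bmod p^N$ in $A_K$. Represent $a$ as $x/t$, with $x$ in $\mathcal O_K$ and $t\in\mathcal O_K\setminus\mathfrak p$. Let $G(X,T)$ be the homogenization of $f$. Then $t_1G(x,t)\in p^N\mathcal O_K$ for some $t_1\in\mathcal O_K\setminus\mathfrak p$.

The predicate for $T_1G(X,T)$ gives lifts $x',t',t_1'$ of the images of $x,t,t_1$ with $t_1'G(x',t')\in p^N\mathcal O_L$. As $\varphi$ is injective, $t'$ and $t_1'$ are units in $A_L$. So $x'/t'$ is the required lift of $\varphi_A(a)$.

For the Witt condition, lift a zero of $w_n$ in $W_n(A_K)$ to $x\in W_n(\mathcal O_{\mathfrak p})$. For suitable $t\in\mathcal O_K\setminus\mathfrak p$, the vector $[t]x=(t^{p^i}x_i)_i$ lies in $W_n(\mathcal O_K)$ and satisfies $w_n([t]x)\in p^{n+1}\mathcal O_K$. Apply $\varphi$, and divide by the unit $\varphi_A(t)^{p^n}$.

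(3) The kernel of $\Phi$ is a prime ideal not containing $p$, so it is zero. The map $\Phi$ is local and fixes $p$, so it preserves $\nu$. On residue fields it extends the injective local map $\mathcal O_K/\mathfrak p_K\to\mathcal O_L/\mathfrak p_L$ induced by $\varphi$. Hence it respects the valuations of $K^\circ$ and $L^\circ$.

Under the further hypotheses, $A_L=\Phi(A_K)+\Phi(\pi)A_L$ for a generator $\pi$ of $p^rA_K$. We use this last assertion only for complete $A_K$, and include completeness among its hypotheses. Surjectivity then follows by successive approximation. ∎

Finally we need the classical theory in residue characteristic $0$, in the following form.

**Lemma 4.3.** *Let $(M,u)$ and $(M',u)$ be henselian of residue characteristic $0$, with a common valued subfield $H$ such that $uM/uH$ is torsion-free. Let their residue fields carry valuations, and write $v$ for the composite valuations. Let $\sigma$ be an embedding of the valued residue field of $M$ into that of $M'$, over the residue field of $H$.*

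1. *If $uM$ embeds over $uH$ in an elementary extension of $uM'$, then $(M,v)$ embeds over $H$ in an elementary extension of $(M',v)$.*
2. *If $\sigma$ is bijective and $uM\equiv_{uH}uM'$, then $(M,v)\equiv_H(M',v)$.*

*Proof.* We use the embedding lemma, a special case of [Ku, Theorem 7.1]. It says that, in this situation, if $M'$ is $|M|^+$-saturated and $\rho:uM\to uM'$ is an embedding over $uH$, then some embedding $(M,u)\to(M',u)$ over $H$ induces $\sigma$ and $\rho$. An embedding inducing $\sigma$ also respects $v$. Passing to a sufficiently saturated elementary extension of $(M',u,v)$ proves part 1.

For part 2, the Keisler–Shelah theorem lets us pass to ultrapowers and assume that there is an isomorphism $\rho$ over $uH$. Take an elementary chain $(M_i,M_i',\sigma_i,\rho_i)_{i\ge0}$ starting at this structure, with each term saturated over the preceding one.

The embedding lemma gives embeddings $M_0\to M_1'$, $M_1'\to M_2$, and so on. Each extends the inverse of the previous one, and induces $\sigma_i,\rho_i$ or their inverses. Torsion-freeness holds at each stage because a group is pure in its elementary extensions. In the union we obtain an isomorphism over $H$ that respects $v$. ∎

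## 5. Proofs of the main theorems

All implications from the valued fields to the rings and groups follow by interpretation. For the existential statements, note that equality in the quotient rings and the $\mathcal L_{\rm Witt}$-predicates are given by inequalities between values of polynomials. The $\mathcal L_{\rm cong}$-predicates are existentially definable. We prove the converses.

### Theorems A and B

Write $R(K)$ for $R_m(K)$ in $\mathcal L_{\rm cong}$, or for $\mathcal O_K/p$ in $\mathcal L_{\rm Witt}$, as appropriate. The hypotheses of Theorem B pass to elementary extensions of $K$.

*Claim. Let $K$ and $L$ be $\aleph_1$-saturated, and let $\varphi:R(K)\to R(L)$ be an injective ring homomorphism preserving the predicates. Then $\varphi_A$ lifts to $A_K\to A_L$.*

We use Lemmas 4.1 and 4.2. If $e(K)<\infty$, apply Proposition 3.5. Otherwise both rings are full, and Theorem 3.1 applies once we check that $A_K$ has infinite level in case (b).

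In that case $A_0=A_{K_0}\subseteq A_K$ is semiperfect modulo $p$. Its value group is dense, hence generated by its elements in $(0,1)$. These are divisible by $p$ by semiperfectness, so the group is $p$-divisible. Given $n$, choose $\xi_0\in A_0$ of value $p^{-n}$. Semiperfectness lets us choose $\xi_1,\dots,\xi_{n-1}$ successively so that
$$\sum_{i\le j}p^i\xi_i^{p^{n-i}}\in p^{j+1}A_0\qquad(j<n).$$
Then choose $\xi_n$ to make $w_n(\xi)=0$. This proves the claim.

**Part 1.** By Keisler–Shelah, followed by a nonprincipal ultrapower over $\mathbb N$, we may assume that $K$ and $L$ are $\aleph_1$-saturated, that there is an isomorphism $\varphi:R(K)\to R(L)$, and that $(vK,vp)\cong(vL,vp)$. Then $uK\cong uL$. If instead the groups are only assumed regular, then $uK$ and $uL$ are nontrivial and divisible, so still $uK\equiv uL$.

The rings $A_K$ and $A_L$ have the same value group. If $e(K)=\infty$, both are full. In Theorem A, the claim for $\varphi$ and $\varphi^{-1}$ gives embeddings in both directions. In case (c) of Theorem B, $A_L/p\cong A_K/p$ is a field, so $e(L)=1$.

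The claim and Lemma 4.2(3) now give $K^\circ\cong L^\circ$. Lemma 4.3(2) with $H=\mathbb Q$ gives $K\equiv L$.

**Part 2.** Take $K$ to be $\aleph_1$-saturated and $L$ to be $|K|^+$-saturated. The inclusion of existential theories gives an injective ring homomorphism $R(K)\to R(L)$ preserving the predicates. Hence there is an embedding $K^\circ\to L^\circ$.

All nontrivial ordered abelian groups have the same existential theory, so $uK$ embeds in an elementary extension of $uL$. By Lemma 4.3(1) with $H=\mathbb Q$, the field $K$ embeds in an elementary extension of $L$. ∎

To recover [JKV], suppose that $\mathcal O_K/p$ is semiperfect. If $e(K)=\infty$, then (b) holds with $K_0=K$. Otherwise a uniformizer of $A_K$ is a $p$th power modulo $p$, which forces $e(K)=1$.

### Theorem C

**Lemma 5.1.** *Let $K\subseteq L$ satisfy $\mathcal O_K/\varpi\preceq_\exists\mathcal O_L/\varpi$ and $vK\preceq_\exists vL$. Then $e(K)=e(L)$, the group $uL/uK$ is torsion-free, and the residue field of $A_L$ is separable over that of $A_K$.*

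*Proof.* The first assertion follows from Lemma 4.1.

Suppose that $|n\gamma-\alpha|\le N\,vp$ with $\gamma\in vL$, $\alpha\in vK$ and $n\geq1$. The same inequality holds for some $\gamma'\in vK$. Then $\gamma$ and $\gamma'$ have the same image in $uL$. This proves the second assertion.

For the third, suppose that $b$ is independent in $A_K$ but not in $A_L$. After scaling by $p$th powers of units, we may take $b$ in $\mathcal O_K$. There are $x_I\in\mathcal O_L$ with $\sum x_I^pb^I\in\mathfrak p_L$ and some $x_J\notin\mathfrak p_L$. So, for some $N$,
$$\Big(\sum x_I^pb^I\Big)^N=0\quad\text{and}\quad x_J^{pN+1}\ne0\qquad\text{in }\mathcal O_L/\varpi.$$
These conditions also have a solution in $\mathcal O_K/\varpi$. With $r=\nu(\varpi)$, lifts of that solution satisfy
$$\nu\Big(\sum x_I^pb^I\Big)\ge \frac rN>\frac{pr}{pN+1}\ge\nu(x_J^p).$$
This contradicts (2). ∎

For both parts of Theorem C we may replace the pair $K\subseteq L$ by an ultrapower. So assume that both fields are $\aleph_1$-saturated.

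**Existential closedness.** Let $K^*\succeq K$ be $|L|^+$-saturated. The hypotheses give embeddings
$$\varphi:\mathcal O_L/\varpi\to\mathcal O_{K^*}/\varpi,\qquad vL\to vK^*,$$
over $\mathcal O_K/\varpi$ and $vK$ respectively. The second induces an embedding $uL\to uK^*$ over $uK$.

By Lemmas 4.1 and 5.1, either Proposition 2.5 or (FS) applies to $A_K\subseteq A_L$. So $\varphi_A$ lifts to an $A_K$-algebra map $A_L\to A_{K^*}$. By Lemmas 4.2(3) and 4.3(1), $L$ embeds over $K$ in an elementary extension of $K^*$. Hence $K\preceq_\exists L$.

**Elementarity.** Keisler–Shelah gives $\aleph_1$-saturated ultrapowers $K^*$ and $L^*$ with isomorphisms
$$\varphi:\mathcal O_{K^*}/\varpi\to\mathcal O_{L^*}/\varpi,\qquad vK^*\to vL^*,$$
over $\mathcal O_K/\varpi$ and $vK$. In particular, $A_{K^*}$ and $A_{L^*}$ have the same value group, and $uK^*\cong uL^*$ over $uK$.

Apply Lemma 5.1 to $K\preceq K^*$. As before, $\varphi_A$ lifts to an $A_K$-algebra map $A_{K^*}\to A_{L^*}$. By Lemma 4.2(3), it induces an isomorphism $(K^*)^\circ\cong(L^*)^\circ$ over $K^\circ$. Lemma 4.3(2) gives $K^*\equiv_KL^*$, so $K\preceq L$. ∎

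### Theorem D

We may assume that $K$ and $L$ are $\aleph_1$-saturated, with isomorphic pointed value groups and an isomorphism $\varphi:\mathcal O_K/p^{d+3}\to\mathcal O_L/p^{d+3}$. Both $A_K$ and $A_L$ are full.

Let $\xi$ be distinguished of level $n\geq2$ over $A_K$, and lift its entries to $x_i\in\mathcal O_{\mathfrak p}$. Then
$$x_0^{p^n}+px_1^{p^{n-1}}\in p^2\mathcal O_{\mathfrak p},\qquad \nu(x_0^{p^n})=1.$$
So the two summands have the same $v$-value, and $vp\in p^{n-1}vK$. Thus $A_K$ has finite level $n\le d$.

Let $\Psi$ be the reduction of $\varphi_A$ modulo $p^3$. For $\xi$ as in (4) we have $w_n(\Psi\xi)\equiv0\bmod p^{n+3}$, because $\varphi_A$ is a homomorphism modulo $p^{d+3}$. By Lemma 3.4 with $s=2$, the reduction of $\varphi_A$ modulo $p$ lifts to $A_K\to A_L$. Apply Lemma 4.2(3) to $\varphi\bmod p$, and conclude by Lemma 4.3(2). ∎

**Corollary 5.2.** *A henselian field $K$ is decidable if and only if $(vK,vp)$ and the $\mathcal L_{\rm cong}$-structure $\mathcal O_K/p$ are. Its existential theory is decidable if and only if that of $\mathcal O_K/p$ is. If $p$ is odd and $e(K)=\infty$, one may use $\mathcal L_{\rm Witt}$ instead.*

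*Proof.* One direction is interpretation. For the other, let $T$ be a recursive axiomatization of the henselian fields in question. By part 1 of Theorem A or B, $T$ together with the theories of the ring and the pointed group axiomatizes $\mathrm{Th}(K)$.

By part 2, the existential sentences true in $K$ follow from $T$ and the existential sentences true in the ring. Likewise, the negations of those false in $K$ follow from $T$ and the negations of those false in the ring. So $\mathrm{Th}_\exists(K)$ and its complement are both recursively enumerable. ∎

## 6. Both hypotheses in Theorem B(a) are needed

Each example below gives two henselian fields with isomorphic pointed value groups and isomorphic $\mathcal L_{\rm Witt}$-structures $\mathcal O/p$, but different existential theories. In particular, Theorem A is false for $\mathcal L_{\rm Witt}$, for every $p$.

**Example 6.1 ($p$ odd, $e=p$).** For $c\in\{1,1+p\}$ let $K_c=\mathbb Q_p(\pi)$ with $\pi^p=pc$. Then $\mathcal O/p=\mathbb F_p[t]/(t^p)$, where $t$ is the class of $\pi$. By Witt vector subtraction, the $\mathcal L_{\rm Witt}$-structure is determined by the sets
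$$Z_n=\{x:w_n(x)\equiv0\bmod p^{n+1}\}.$$
We have $Z_0=\{0\}$ and $Z_1=\{(tz,-z^p): z\in\mathcal O/p\}$. For $n\ge2$ we have $p^{n-1}\ge n+1$, so $Z_n=(t)\times Z_{n-1}$. None of these sets depends on $c$.

However, $p$ is a $p$th power in $K_1$ and not in $K_{1+p}$. Otherwise $K_{1+p}$ would contain $p$th roots of both $p$ and $1+p$. These two elements are independent modulo $p$th powers in $\mathbb Q_p$, and hence in $\mathbb Q_p(\zeta_p)$. Kummer theory would then give $[K_{1+p}:\mathbb Q_p]\ge p^2$.

**Example 6.2 ($p=2$, $e=\infty$).** In $\overline{\mathbb Q}_2$ choose $\pi_0=\sqrt2$ and $\pi_{i+1}^3=\pi_i$. The element $\varepsilon_0=\sqrt5$ lies in $1+2\mathcal O_{\mathbb Q_2(\sqrt5)}$. Cubing is bijective on this group, so we can choose $\varepsilon_{i+1}$ in it with $\varepsilon_{i+1}^3=\varepsilon_i$. Put
$$K=\bigcup_i\mathbb Q_2(\pi_i),\qquad L=\bigcup_i\mathbb Q_2(\varepsilon_i\pi_i).$$
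The generators are roots of the Eisenstein polynomials $X^{2\cdot3^i}-2$ and $X^{2\cdot3^i}-10$. So the value groups agree, both residue fields are $\mathbb F_2$, and
$$\mathcal O_K=\bigcup_i\mathbb Z_2[\pi_i],\qquad\mathcal O_L=\bigcup_i\mathbb Z_2[\varepsilon_i\pi_i].$$
Since $\varepsilon_i\equiv1\bmod2$, the rings $\mathcal O_K/2$ and $\mathcal O_L/2$ are the same $\mathcal L_{\rm Witt}$-substructure of $\mathcal O_{\overline{\mathbb Q}_2}/2$.

But $\sqrt2\in K$ and $\sqrt2\notin L$. Indeed, $L$ contains $\sqrt{10}$ and does not contain the unramified extension $\mathbb Q_2(\sqrt5)$.

## References

[ADJ] S. Anscombe, P. Dittmann, F. Jahnke, *Ax–Kochen–Ershov principles for finitely ramified henselian fields*, Trans. Amer. Math. Soc. (2024); arXiv:2305.12145.

[AK] S. Anscombe, F.-V. Kuhlmann, *Notes on extremal and tame valued fields*, J. Symb. Log. 81 (2016).

[vdD] L. van den Dries, *Lectures on the model theory of valued fields*, in: Model Theory in Algebra, Analysis and Arithmetic, Lecture Notes in Math. 2111, Springer, 2014.

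[JK] F. Jahnke, K. Kartas, *Beyond the Fontaine–Wintenberger theorem*, arXiv:2304.05881.

[JKV] F. Jahnke, M. Ketelsen, F. Vermeulen, *AKE principles in roughly deeply ramified henselian valued fields*, arXiv:2609.15376.

[KST] M. Kerz, F. Strunk, G. Tamme, *Towards Vorst's conjecture in positive characteristic*, Compos. Math. 157 (2021).

[KL] G. B. Klatt, L. S. Levy, *Pre-self-injective rings*, Trans. Amer. Math. Soc. 137 (1969).

[Ku] F.-V. Kuhlmann, *The algebra and model theory of tame valued fields*, J. Reine Angew. Math. 719 (2016).

[LL1] J. Lee, W. Lee, *On the structure of certain valued fields*, Ann. Pure Appl. Logic 172 (2021), 102927.

[LL2] J. Lee, W. Lee, *On the structure of certain valued fields II*, arXiv:2610.08395.

[Ma] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.
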